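\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\B}{\mathcal B}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\U}{\mathcal U}
\newcommand{\N}{\mathcal N}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\Hi}{\mathcal H}
\newcommand{\Sy}{\mathfrak S}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\qed}{\hfill$\square$\medskip}

\title{Classification of unitary $W$-symmetric CFTs at $c=\mathrm{rank}$\\ from their monodromy groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the unitary two-dimensional CFTs with discrete spectrum that contain the Casimir $W$-algebra of a simply laced Lie algebra, at central charge equal to the rank. This covers $W_N$ symmetry at $c=N-1$ for every $N$. Assuming locality and modular covariance, but not rationality, we prove that every such theory is an orbifold of a Narain theory by a finite group. The result extends to arbitrary rank the recent classification of $c=1$ CFTs. The proof attaches to the theory a compact group of monodromies, and shows that integrality of the spectrum forces the identity component of this group to be a torus.
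\end{abstract}

\section{Introduction}

The central charge decides how much is known about unitary solutions of the conformal bootstrap. For $c<1$ they are classified \cite{KL}. For $c>1$ the number of Virasoro primaries grows exponentially, and no classification is in sight. At the threshold $c=1$, Ginsparg \cite{Gin} proposed a list of the theories with discrete spectrum: the compact boson, its $\Z_2$ orbifold (the Ashkin-Teller line), and three exceptional orbifolds of the $SU(2)_1$ model. Rational partition functions were treated in \cite{Kir}, and chiral algebras in \cite{Car,Xu,GR,CGG,SXu}. Eberhardt and Levine \cite{EL} have recently shown that the list is complete without assuming rationality. They determine the partition functions rigorously, and then reconstruct the theories by arguments formulated in the language of physics.

Every simply laced Lie algebra of rank $r$ has a threshold of the same kind, namely its $W$-algebra at $c=r$. Gavrylenko and Santachiara \cite{GS} built crossing invariant functions at $c=1$ from distributions of monodromy data, and asked whether CFTs can be classified in such terms. They also predicted four kinds of $W_N$ theories at $c=N-1$. Two have continuous spectrum, and generalize the Runkel-Watts theory \cite{RW,Fre,GaS} and the analytic Liouville theory. The other two have discrete spectrum, and generalize the Ashkin-Teller model and the orbifolds of $SU(2)_1$. Many orbifold examples are known \cite{KT,DW}. We know of no completeness result for these symmetries that allows irrational theories and $r>1$.

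In this paper we prove such a result for all simply laced algebras: \emph{a unitary CFT with discrete spectrum and $W$ symmetry at $c=r$ is an orbifold of a Narain theory by a finite group}. The precise statement is Theorem \ref{main}. It identifies the local operator algebras of the theory, and hence more than its spectrum.

Three ingredients have precedents in rank one. The use of Cohen's idempotent theorem for a Fourier self-dual density of states, and the idea of gauging back to a free theory, appear in \cite{EL}. The use of Doplicher-Roberts duality for degenerate fields appears in \cite{Car,Xu}. The main obstacle in higher rank is that null vectors make the density of states negative along a whole arrangement of walls. Already for $r=1$, bounding this density is the hardest step of \cite{EL}. We avoid a global bound. We first extract a compact group $K$ from the operator algebra, and then localize the density at generic elements of its identity component. A positivity property of Verlinde loops then replaces the case by case study of partition functions.

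\section{$W$-algebra -- current algebra relation}

We collect here the representation theory that we need.

\subsection{Level one currents and Casimir algebras}

Let $\mathfrak g_L,\mathfrak g_R$ be semisimple simply laced Lie algebras of rank $r$. Denote by $G$ the compact adjoint group of $\mathfrak g_L\oplus\mathfrak g_R$, by $T$ a maximal torus, by $R\subset Q$ the roots and the root lattice, and by $\Sy$ the Weyl group. The space of momenta $E=Q\otimes\mathbb R=E_L\oplus E_R$ has a Euclidean product $x\cdot y$, for which roots have square $2$, and an indefinite product
$$\langle x,y\rangle=x_L\cdot y_L-x_R\cdot y_R\,.$$
The \emph{monodromy} of $x\in E$ is the element $g(x)\in T$ with $g(x)^\beta=e^{2\pi i\langle\beta,x\rangle}$ for all $\beta\in Q$.

We work with local conformal nets on the cylinder $\mathbb R\times S^1$ \cite{BGL,KL}. Such a net assigns von Neumann algebras to double cones. They commute at spacelike separation and are conformally covariant, with positive energy, integer spins and a unique vacuum $\Omega$. We write $\B(I)$ for the algebra of the double cone based on an interval $I$ of the time-zero circle, and $I'$ for the complementary interval. Then $\B(I)$ is a type III factor for which $\Omega$ is cyclic and separating. Its commutant is $\B(I')$, its modular group acts geometrically, and it is the intersection of the algebras of larger intervals. We remove a point $\infty$ from the circle and call the rest \emph{the line}. On the line, $I_1<I_2$ means that $I_1$ lies to the left of $I_2$. We put $H=L_0+\bar L_0-r/12$.

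Let $\V$ be the net generated by the left and right level one currents of $\mathfrak g_L$ and $\mathfrak g_R$. For a closed subgroup $K\subset G$, let $\V^K$ be the fixed point net. Then $\V^T$ is the Heisenberg net. Its Fock representations $F_y$, $y\in E$, have lowest vector $|y\rangle$ of weights $(|y_L|^2/2,|y_R|^2/2)$. The Casimir net is $\W=\V^G$. It is generated by the vertex algebra $W$ of $G$-invariant currents \cite{CKLW}. We use the following facts.

\begin{itemize}
\item[(F1)] The algebra $W$ is the product of the principal $W$-algebras of $\mathfrak g_L$ and $\mathfrak g_R$ at $c=r$. It lies in the Weyl invariants of the Heisenberg algebra. It is strongly generated by elements $a_i=P_i(h_{-1})\Omega+(\text{terms with fewer currents})$, where the $P_i$ are basic Weyl invariants. The eigenvalues of zero modes on $|y\rangle$ identify its Zhu algebra with $\mathbb C[E]^{\Sy}$ \cite{FKRW,Ara}.

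\item[(F2)] The net $\W$ is strongly additive \cite{Xu}: deleting a point from an interval does not change the algebra it generates. It follows that $\W(I)'\cap\B(I)=\mathbb C$ whenever $\B\supset\W$ has the same stress tensor. Indeed, an element of this intersection commutes with $\W(I)$ and $\W(I')$, hence with $H$, and so maps $\Omega$ to a multiple of $\Omega$.

\item[(F3)] By (F2), $G$ acts minimally on $\V(I)$. This has two consequences \cite{DR,ILP}. First, every von Neumann algebra between $\W(I)$ and $\V(I)$ equals some $\V^K(I)$. Second, every finite-dimensional unitary representation $\nu$ of $K$ is carried by a \emph{multiplet} $\psi_i\in\V(I)$, with $\psi_i^*\psi_j=\delta_{ij}$ and $\sum_i\psi_i\psi_i^*=1$. The multiplets generate $\V(I)$ over $\V^K(I)$. The maps $\theta_\nu(n)=\sum_i\psi_in\psi_i^*$ are localized endomorphisms of $\V^K$ of finite index. For irreducible $\nu$ they are the sectors that occur in the vacuum space of $\V$.

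\item[(F4)] Fock modules integrate to representations of the nets by smearing the currents. For modules that integrate in this way, module maps and intertwiners of the net are the same \cite{Gui}. We use one symbol for the module and the representation.
\end{itemize}

\subsection{Twisted representations and Verlinde loops}

For $x\in E$, the path $\varphi\mapsto g(\varphi x/2\pi)$, $0<\varphi<2\pi$, acts on the algebras of the line as a gauge transformation. It turns the vacuum representation of $\V$ into an irreducible representation $\pi_x$ on the line. The restriction of $\pi_x$ to $\V^T$ extends to the circle, and its space is
$$\Hi_x=\bigoplus_{y\in x+Q}F_y\,.$$
On an interval containing $\infty$, this extension is the restriction of a representation of $\V$ that equals $\pi_x$ on one side of $\infty$ and $\pi_x\circ g(x)$ on the other. We orient the line so that $g(x)$ appears at its right end.

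Let $\nu$ be a representation of $K$, and let $I_-<I_+$. Take a multiplet $\psi_i\in\V(I_+)$ of type $\nu$ and a multiplet $\bar\psi_i\in\V(I_-)$ of the conjugate type. The element $u_\nu=\sum_i\psi_i\bar\psi_i$ is $K$-invariant. It belongs both to $\V^K(J)$ and to $\V^K(J^\infty)$, where $J$ joins $I_-$ to $I_+$ along the line and $J^\infty$ joins them through $\infty$. In a representation $\pi$ of $\V^K$ we define the \emph{Verlinde loop}
\begin{equation}\label{loop}
D_\nu=\pi_J(u_\nu)^*\,\pi_{J^\infty}(u_\nu)\,.
\end{equation}
Other multiplets differ from these by unitaries of $\V^K(I_\pm)$, which cancel in \eqref{loop}. So $D_\nu$ depends only on the class of $\nu$, and it is additive in $\nu$. For a representation $\lambda$ of $G$ we have $D_\lambda=D_{\lambda|_K}$. In $\Hi_x$,
\begin{equation}\label{string}
\pi_{J^\infty}(u_\lambda)=\pi_x(u_\lambda^g),\qquad u^g_\lambda=\sum_i g(\psi_i)\,\bar\psi_i,\qquad g=g(x)\,.
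\end{equation}
Hence $D_\lambda$ acts on $F_y$ as the character $\chi_\lambda(g(y))$. For $r=1$ these are the commuting loop operators of \cite{ILT,GS}.

\subsection{Unitary representations in terms of Fock modules}

For $p\in E$ let $R_p=\{\alpha\in R:\alpha\cdot p\in\Z\}$. Let $\Sy_p$ be its Weyl group and $Q_p$ its root lattice. Let $\rho_p$ be the Weyl vector of a positive system in $R_p$ for which $p$ is dominant.

The centralizer $Z$ of $g(x)$ in $G$ has root system $R_x$. Its identity component $Z^0$ acts projectively on $\Hi_x$ by zero modes of currents. This action commutes with $\W$, and its weight spaces are the $F_y$. Therefore
\begin{equation}\label{SW}
\Hi_x=\bigoplus_{p\in(x+Q)/\Sy_x}V_p\otimes M_p\,,
\end{equation}
where $V_p$ is irreducible with extremal weight $p$, and $M_p$ is a $W$-module with lowest vector $|p\rangle$. By Weyl's character formula, traces over $M_p$ can be computed from
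\begin{equation}\label{weyl}
M_p=\sum_{w\in\Sy_p}\epsilon(w)\,F_{p+\rho_p-w\rho_p}\,.
\end{equation}
The next statement is of a familiar kind, see \cite{FKRW}. We prove it in the form we need.

\begin{proposition}\label{modules}
The irreducible unitary $W$-modules are exactly the $M_p$, with $p\in E/\Sy$.
\end{proposition}

\pf We first show that $M_p$ is irreducible. By \eqref{string}, the algebra generated by $\W$ on $\Hi_x$ contains every $\pi_x(u_\lambda^g)$. An element $h\in G$ sends $u_\lambda^g$ to $u_\lambda^{hgh^{-1}}$, so the common stabilizer of these elements is $Z$. By (F3), the algebra contains $\pi_x(\V^Z(J))$ for every interval $J$ of the line.

The components of $Z$ are represented by Weyl elements $w$ with $g(wx)=g(x)$, taken modulo $\Sy_x$. Moreover $wx\in x+Q$ only if $w\in\Sy_x$. So the irreducible representations $\pi_x\circ h$, $h\in Z/Z^0$, have different Fock content and are inequivalent. In their direct sum $Z$ is implemented projectively, and $\V$ generates all block diagonal operators. Averaging over $Z$ shows that $\pi_x(\V^Z)$ generates the full commutant of $Z^0$ on $\Hi_x$. Thus each $M_p$ in \eqref{SW} is irreducible.

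Conversely, let $v$ be the lowest vector of an irreducible unitary module. By (F1) the module is determined by a character $\chi$ of $\mathbb C[E]^\Sy$. Unitarity makes $\chi$ real on real polynomials. We must show that $\chi$ is evaluation at a real point.

In a Fock module, the mode $(a_i)_{-1}$ sends $|y\rangle$ to a level one vector $X_i(y)\in E\otimes\mathbb C$. The polynomial map $X_i$ is Weyl equivariant, and equals $\nabla P_i$ up to terms of lower degree. Equivariant polynomial maps are generated over the invariants by the $\nabla P_i$ \cite{Sol}. By induction on the degree, $\nabla P_i=\sum_jf_{ij}X_j$ with invariant $f_{ij}$.

The scalar product of $(a_i)_{-1}v$ and $(a_j)_{-1}v$ is the value of $\chi$ on a fixed element of the Zhu algebra. The Fock modules show that this element is $\overline{X_i}\cdot X_j$. Hence the vectors $\sum_j\chi(f_{ij})(a_j)_{-1}v$ have Gram matrix $\chi(\nabla P_i\cdot\nabla P_k)$, which is therefore positive semidefinite. The theorem of Procesi and Schwarz \cite{PS} says that a real character with this property is evaluation at a point of $E$. \qed

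\section{CFTs at $c=r$}

\subsection{Definitions}

A \emph{compact CFT with $W$ symmetry} is a local conformal net $\B$, on a Hilbert space $\Hi$, with the following properties.
\begin{itemize}
\item[(A)] It contains $\W$, with the same stress tensor. The action of $\W$ on $\Hi$ is obtained by smearing the currents of a unitary $W$-module.
\item[(B)] The operator $e^{-2\pi tH}$ is trace class for all $t>0$.
\item[(C)] The torus one-point functions of $W$ are modular covariant \cite{Zhu}. That is, if $a\in W$ has weights $(k,\bar k)$ in the cylinder coordinate and zero mode $o(a)$, then
$$Z_a(\tau)=\tr_\Hi\, o(a)\,q^{L_0-r/24}\,\bar q^{\bar L_0-r/24}\qquad\text{satisfies}\qquad Z_a(-1/\tau)=\tau^k\bar\tau^{\bar k}Z_a(\tau)\,,$$
where $q=e^{2\pi i\tau}$.
\end{itemize}
Unitarity is built into the notion of a net, and locality plays the role of crossing symmetry.

\subsection{Narain theories and their orbifolds}

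Let $\Lambda\subset E$ be a lattice that is even and self-dual for $\langle\,,\rangle$. The \emph{Narain theory} $\N_\Lambda$ is the local extension of the Heisenberg net on $\bigoplus_{y\in\Lambda}F_y$. It exists and is unique up to isomorphism \cite{AGT}.

Let a finite group $\Gamma$ act faithfully on a net $\N$. An orbifold is obtained by adding a twist field for each group element and then taking invariants \cite{DVVV,Mug}. Precisely, we call $\B$ an \emph{orbifold of $\N$ by $\Gamma$} if there is a $\Gamma$-graded net on the line,
$$\C(I)=\bigoplus_{\gamma\in\Gamma}\C_\gamma(I),\qquad \C_1(I)=\N(I),\qquad\C_\gamma(I)=\N(I)\Sigma_\gamma\,,$$
with two properties. First, the $\Sigma_\gamma$ are unitary twist fields: $\Sigma_\gamma n=n\Sigma_\gamma$ if $n\in\N$ is localized to the right of $I$, and $\Sigma_\gamma n=\gamma(n)\Sigma_\gamma$ if it is localized to the left. Second, the action of $\Gamma$ extends to $\C$, conjugates the grading, and has $\B$ as its fixed point net.

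\subsection{The classification}

\begin{theorem}\label{main}
Let $\B$ be a compact CFT with $W$ symmetry. Then there are an even self-dual lattice $\Lambda$ of signature $(r,r)$ and a finite group $\Gamma$ such that $\B$ is an orbifold of $\N_\Lambda$ by $\Gamma$.

More precisely, there is a closed subgroup $K\subset G$ whose identity component is a torus $S$, such that $\Gamma=K/S$. The net $\N_\Lambda$ contains $\V^S$, and the action of $\Gamma$ on $\N_\Lambda$ extends its natural action on $\V^S$.
\end{theorem}

Here is an outline of the proof. The fields with momenta in $Q$ form a subnet $\V^K$, and all other fields have monodromy in $K$ (section \ref{sec:K}). Modular covariance says that at high energy the monodromies are distributed according to the Haar measure of $K$. Integrality says that the momenta lie generically on finitely many lattices, so that the monodromies are distributed uniformly on cosets of tori. By Weyl's integration formula, these two statements are compatible only if the identity component $K^0$ is abelian (section \ref{sec:torus}). Gauging the representations of $K/K^0$ then restores $r$ free currents on each side (section \ref{sec:gauge}).

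\section{Monodromy group of a CFT}\label{sec:K}

From now on $\B$ is a compact CFT with $W$ symmetry. By (A), (B) and Proposition \ref{modules}, $\Hi$ is a direct sum of modules $M_p$. We regard their multiplicities $N(p)$ as a Weyl invariant function on $E$ with locally finite support.

\subsection{Charged fields}

The first lemma is a version of a result of \cite{ILP}. It does not use (B) or (C).

\begin{lemma}\label{charged}
Let $\W\subset\D\subset\B$ be conformal nets with the same stress tensor. Let $\theta$ be an irreducible endomorphism of $\D$ of finite index, localized in $I$. Put
$$X_\theta=\{\phi\in\B(I):\ \phi n=\theta(n)\phi\ \text{ for all local } n\in\D\}\,.$$
Restricting $\phi^*$ to the vacuum space of $\D$ gives a bijection from $X_\theta$ onto the intertwiners from $\theta$ to $\Hi$.
\end{lemma}

\pf The map is injective because $\Omega$ is separating. Let $v$ be an isometric intertwiner. For $m\in\B(I')$, the operator $v^*mv$ lies in $\theta(\D(I))'$. This algebra contains $\D(I')$ with finite index $d^2$. So it has a conditional expectation $\mathcal E$ onto $\D(I')$ with $\mathcal E(x)\ge d^{-2}x$ for $x\ge0$.

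Now $m\mapsto\mathcal E(v^*mv)$ is a normal conditional expectation of $\B(I')$ onto $\D(I')$. By (F2) there is only one, and it preserves the vacuum. Hence $\|mv\Omega\|\le d\|m\Omega\|$. The map $m\Omega\mapsto mv\Omega$ therefore defines an element $\phi^*\in\B(I')'=\B(I)$, which extends $v$. Finally $n\phi^*\Omega=v\theta(n)\Omega=\phi^*\theta(n)\Omega$ for local $n\in\D$, so $\phi\in X_\theta$. \qed

In particular, a unitary of $\D$ that transports $\theta$ to another interval also transports $X_\theta$ into the algebra of that interval.

\subsection{The group $K$}

\begin{proposition}\label{group}
There is a closed subgroup $K\subset G$ such that $\W\subset\V^K\subset\B$, and such that the vacuum space of $\V^K$ is the sum of all submodules $M_\lambda\subset\Hi$ with $\lambda\in Q$. Thus $N(\lambda)=\dim V_\lambda^K$.
\end{proposition}

\pf We follow the approach of \cite{Car,Xu}. For a representation $\lambda$ of $G$, let $H_\lambda\subset\V(I)$ be the span of a multiplet, and let $X_\lambda=X_{\theta_\lambda}\subset\B(I)$. By (F2), $X_\lambda$ is a Hilbert space with scalar product $\phi^*\phi'$. Intertwiners of representations are elements of $\W(I)$, and act on the $X_\lambda$ by multiplication. Also
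$$X_\lambda X_{\lambda'}\subset X_{\lambda\otimes\lambda'},\qquad X_\lambda^*X_{\lambda\otimes\lambda'}\subset X_{\lambda'}\,.$$
So $\lambda\mapsto X_\lambda$ is a weak unitary tensor functor. By the duality theorem of \cite{PR,Nes}, such a functor is given by the multiplicity spaces, with their products, of an ergodic action of $G$ on a $C^*$-algebra.

Transport $\phi\in X_\lambda$ and $\phi'\in X_{\lambda'}$ to disjoint intervals, where they commute. This gives $\phi'\phi=\varepsilon\phi\phi'$, with $\varepsilon\in\W$ built from the transporters. The same computation in $\V$ gives $\psi'\psi=\varepsilon\psi\psi'$, so $\varepsilon$ is the flip of $\lambda\otimes\lambda'$. Hence the ergodic algebra is commutative, and equals $C(G/K)$ for some $K$. We obtain unitaries $\iota:X_\lambda\to H_\lambda^K$ that respect products and intertwiners.

The elements $n\phi$, with $n\in\W$ local and $\phi\in X_\lambda$, span a $*$-algebra. Indeed, let $e,\bar e\in\W(I)$ solve the conjugate equations for $\lambda$. Then $\phi^*e\in X_{\bar\lambda}$ and $\phi^*=\bar e^*(\phi^*e)$. The assignment $n\phi\mapsto n\,\iota(\phi)$ respects products and adjoints. It also respects vacuum expectation values, which vanish on both sides when $\lambda$ is irreducible and nontrivial. By (F3), and by transporting the fields to other intervals, it identifies $\V^K$ with a subnet of $\B$ on the line. The identification is covariant because $\W$ generates the conformal group. The statement about multiplicities follows from Lemma \ref{charged}. \qed

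We call $K$ the \emph{monodromy group} of $\B$. After a conjugation, $T$ contains a maximal torus $S$ of $K^0$. Let $Y\subset T$ be the set of elements that are conjugate in $G$ to an element of $K$.

Each component of $K$ is covered by the conjugates of one coset of a torus inside a topologically cyclic subgroup \cite[IV.4]{BtD}. Such a subgroup is conjugate into $T$. Hence $Y$ is a finite union
\begin{equation}\label{Y}
Y=\bigcup_jt_jS_j\,,
\end{equation}
where $t_j$ has finite order and $S_j$ is a torus with $\dim S_j\le\dim S$. The identity component of $K$ gives the tori $wS$, $w\in\Sy$. The other components give cosets that do not contain $1$.

\subsection{Verlinde loops and their positivity}

\begin{lemma}\label{loops}
Let $\nu$ be a representation of $K$.
\begin{itemize}
\item[(a)] If $b\in\B(I)$ and $I_-<I<I_+$, then $u_\nu^*bu_\nu\in\B(I)$ and $D_\nu b\Omega=u_\nu^*bu_\nu\Omega$. The loop $D_\nu$ commutes with $\V^K$ and with the conformal group.
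\item[(b)] If $N(p)\neq0$, then $g(p)\in Y$.
\item[(c)] $\tr D_\nu e^{-2\pi tH}\ge0$ for all $t>0$.
\end{itemize}
\end{lemma}

\pf (a) Here $u_\nu$ stands for $\pi_J(u_\nu)$. The operator $\pi_{J^\infty}(u_\nu)$ commutes with $b$ and agrees with $u_\nu$ on the vacuum. This gives the formula. The element $u_\nu^*bu_\nu$ does not depend on the multiplets, because a change of multiplets commutes with $b$. Taking them arbitrarily close to $I$ shows that it lies in $\B(I)$. The formula then shows that $D_\nu$ is independent of $I$. Since $u_\nu$ commutes with $\V^K(I)$, so does $D_\nu$, and (F2) gives the last claim.

(b) Let $f=\sum_\lambda c_\lambda\chi_\lambda$ be a finite combination of characters of $G$ that vanishes on $K$. By additivity $\sum_\lambda c_\lambda D_\lambda=0$ on $\Hi$, so $f(g(p))=0$. By \eqref{Y}, the common zero set of these functions in $T$ is $Y$.

(c) Let $I$ be a half circle, $M=\B(I)$, and $\Delta$ its modular operator. Consider a normal completely positive map $\Phi$ between von Neumann algebras with faithful states, and its $L^2$ version $\Delta^{1/4}m\Omega\mapsto\Delta^{1/4}\Phi(m)\Omega$. When this operator is bounded, it preserves the natural cones, also after tensoring with matrices. It is a contraction when $\Phi$ is a unital homomorphism that preserves the states.

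By (a), $D_\nu$ is the $L^2$ version of $b\mapsto u_\nu^*bu_\nu$. Put $H_0=L_0+\bar L_0$. We apply the identity $\Delta_1^{1/4}\Delta_2^{-is}\Delta_1^{-1/4}=e^{-2\pi sL_0}$ of \cite[section 2]{BDL} to both chiralities. It says that $e^{-\pi tH_0}$ is the $L^2$ version of a M\"obius transformation $\kappa$ that shrinks the double cone into itself. By (B) and \cite[section 5]{BDL}, there is a type I factor $\mathcal F$ with $\kappa(M)\subset\mathcal F\subset M$. Thus $e^{-\pi tH_0}=T_2T_1$, where $T_1$ and $T_2$ are the $L^2$ versions of $\kappa:M\to\mathcal F$ and of the inclusion $\mathcal F\subset M$. Then
$$\tr D_\nu e^{-2\pi tH_0}=\tr\mathcal T,\qquad \mathcal T=T_1D_\nu e^{-\pi tH_0}T_2\,.$$
The operator $\mathcal T$ is trace class. It is a completely positive map on $L^2(\mathcal F)$, which is a space of Hilbert-Schmidt operators. Let $e_{ij}$ be matrix units. The operator $\xi_n=\sum_{i,j\le n}e_{ij}\otimes e_{ij}$ is positive, so
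$$\sum_{i,j\le n}(e_{ij},\mathcal Te_{ij})=(\xi_n,(\mathcal T\otimes1)\xi_n)\ge0\,.$$
The left side tends to $\tr\mathcal T$ as $n\to\infty$. \qed

\section{Abelian monodromy from modular invariance}\label{sec:torus}

\subsection{The density of states}

Guided by \eqref{weyl}, we define
\begin{equation}
\mu=\sum_{p\in E/\Sy}N(p)\sum_{w'\in\Sy}\sum_{w\in\Sy_p}\epsilon(w)\,\delta_{w'(p+\rho_p-w\rho_p)}\,.
\end{equation}
This measure is Weyl invariant, has locally finite support, and has integer masses $\mu(y)$ of both signs. Write $V_p[y]$ for a weight space of $V_p$. Then, for some constant $C$,
\begin{equation}\label{invert}
\sum_y\dim V_p[y]\,\mu(y)=|\Sy_p|\,N(p)\,,\qquad|\mu(y)|\le C\sum_{\beta\in Q_y,\ |\beta|\le C}N(y+\beta)\,.
\end{equation}
The inequality is immediate. For the identity, note that if $p'\in p+Q_p$, then $\sum_w\epsilon(w)\dim V_p[p'+\rho_{p'}-w\rho_{p'}]$ is the multiplicity of $V_{p'}$ in $V_p$. Moreover, exactly $|\Sy_p|$ elements $w'$ satisfy $w'p\in\Sy_pp$.

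We take Fourier transforms with the kernel $e^{-2\pi i\langle x,y\rangle}$.

\begin{lemma}\label{poisson}
The measures $N$ and $|\mu|$ have polynomial growth, and $\hat\mu=\mu$. On the support of $\mu$ we have $\langle x,x\rangle\in2\Z$ and $g(x)\in Y$.
\end{lemma}

\pf The claims on the support follow from integrality of spins and Lemma \ref{loops}(b). By \eqref{weyl} and the Weyl denominator formula,
$$\eta(it)^{2r}\tr e^{-2\pi tH}=\sum_{p\in E/\Sy}N(p)\,e^{-\pi t|p|^2}\prod_{\alpha\in R_p^+}\big(1-e^{-2\pi t\,\alpha\cdot(p+\rho_p)}\big)\,.$$
By (C) with $a=\Omega$, the left side is $O(t^{-r})$ as $t\to0$. Each factor in the product is at least $1-e^{-2\pi t}$. This gives polynomial growth.

Let $\phi_a(y;\tau)$ be the trace in (C), taken over $F_y$. For a product of Heisenberg currents $h[-n]$, Wick's theorem \cite{MT} expresses it as the character of $F_y$ times a sum over partial pairings. An unpaired current gives $\delta_{n,1}\,h\cdot y$. A pair gives a multiple of the Eisenstein series $E_{n+n'}(\tau)$. Only $E_2$, which comes from $n=n'=1$, fails to be modular. In this normalization $E_2(-1/\tau)=\tau^2E_2(\tau)-\tau/2\pi i$. So for one left-moving boson the generating function of the modes with $n=1$,
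$$\phi(y,z;\tau)=\eta(\tau)^{-1}\exp\big(\pi i\tau y^2+zy+\tfrac12E_2(\tau)z^2\big)\,,$$
satisfies $\phi(y,z/\tau;-1/\tau)=\hat\phi(y,z;\tau)$, by Gaussian integration in $y$. The right movers give the complex conjugate formula. Therefore
$$\phi_a(\,\cdot\,;-1/\tau)=\tau^k\bar\tau^{\bar k}\,\hat\phi_a(\,\cdot\,;\tau)\,.$$
By \eqref{weyl}, $|\Sy|Z_a=\int\phi_a\,d\mu$. So (C) says that $\hat\mu-\mu$ annihilates $\phi_a(\,\cdot\,;i)$ for all $a\in W$.

Each of these functions is $e^{-\pi|y|^2}$ times a Weyl invariant polynomial. By (F1) every homogeneous invariant occurs as a leading term, so all invariant polynomials occur. Since $\hat\mu-\mu$ is Weyl invariant, it annihilates all Hermite functions, and vanishes. \qed

Let $m_K$ be the Weyl invariant probability measure on $T$ that integrates class functions of $G$ as the Haar measure of $K$ does. It is invariant under inversion. Proposition \ref{group} and \eqref{invert} give
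\begin{equation}\label{haar}
\mu(\beta)=|\Sy|\int_Tt^{-\beta}\,dm_K(t)\,,\qquad\beta\in Q\,,
\end{equation}
since both sides are Weyl invariant and have the same pairing with every character.

Next apply $\hat\mu=\mu$ to the test function $\chi_\lambda(g(x))e^{-\pi t|x|^2}$. As $t\to0$ its Fourier transform concentrates at the weights of $\lambda$, and we find
$$\tr D_\lambda e^{-2\pi tH}=\big(\dim V_\lambda^K+o(1)\big)Z_0(t)\,,\qquad Z_0(t)=t^{-r}\eta(it)^{-2r}\,.$$
Decompose $\lambda$ under $K$. The trivial summands already account for the whole leading term, and the other summands contribute non-negative amounts by Lemma \ref{loops}(c). Every irreducible representation $\nu$ of $K$ occurs in some $\lambda$. Hence
\begin{equation}\label{thermal}
\tr D_\nu e^{-2\pi tH}=\big(\delta_{\nu,1}+o(1)\big)Z_0(t)\qquad(t\to0)\,.
\end{equation}

\subsection{Localization at generic monodromy}

A measure is \emph{translation bounded} if its total variation on unit balls is uniformly bounded. We regard trigonometric polynomials on $T$ as functions on $E$ through $g$. They are then periodic under $Q$.

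\begin{lemma}\label{local}
There is a trigonometric polynomial $P\ge0$ on $T$, with integer coefficients and not identically zero on $S$, such that $\sigma=P\mu$ is translation bounded.
\end{lemma}

\pf For $\beta\in Q$, let $A_\beta$ be multiplication by $g(x)^\beta$ and let $B_\beta$ be translation by $\beta$. All these operators commute. Conjugation by the Fourier transform sends $A_\beta$ to $B_\beta$. Conjugation by $e^{\pi i\langle x,x\rangle}$ sends $B_\beta$ to $A_\beta B_\beta$. Both transformations fix $\mu$. So a relation $f(A)\mu=0$ remains true after the substitution
\begin{equation}\label{subst}
A_\beta\mapsto A_\beta^aB_\beta\,,\qquad a\in\Z\,.
\end{equation}

\emph{Step 1: restricting the support.} Let $R'$ be the set of roots that are trivial on $S$. Let $Y_1,\dots,Y_k$ be those cosets in \eqref{Y} whose torus differs from $S$. Their tori do not contain $S$, for reasons of dimension. So there are characters $\beta_i\in Q$ that equal $1$ on $Y_i$ and are nontrivial on $S$.

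On each coset $t_jS\ne S$ in \eqref{Y}, some character that is trivial on $S$ equals a root of unity different from $1$. A cyclotomic polynomial in this character vanishes on $t_jS$ and not on $S$. Let $P_0$ be the product of these polynomials, of all the $1-t^{\beta_i}$, and of the $1-t^\alpha$ with $\alpha\in R\setminus R'$. Then $\sigma_0=P_0\mu$ is supported at points $x$ with $g(x)\in S$ and $R_x=R'$.

\emph{Step 2: periodicity across the walls.} Choose $m\ge1$ with $t_j^m=1$ for all $j$, and let $\alpha\in R'$. Since $\mu$ is supported over $Y$,
$$(1-A_{m\alpha})\prod_{i=1}^k(1-A_{\beta_i})\,\mu=0\,.$$
Apply \eqref{subst}, multiply by $P_0$, and use $A_\alpha\sigma_0=\sigma_0$. We get
$$f_a\,(1-B_{m\alpha})\sigma_0=0\,,\qquad f_a=\prod_{i=1}^k(1-A_{\beta_i}^aB_{\beta_i})\,,\qquad a=0,\dots,k\,.$$
Treat the $A_{\beta_i}$ and $B_{\beta_i}$ as independent invertible variables. At a common zero of $f_0,\dots,f_k$, two values of $a$ use the same factor $i$, so $A_{\beta_i}^{k!}=1$. By the Nullstellensatz, some power $P_1$ of $\prod_i(1-A_{\beta_i}^{k!})$ lies in the ideal generated by the $f_a$.

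Put $P=|P_0P_1|^2$. It does not vanish identically on $S$. The measure $\sigma=P\mu$ is periodic under $mQ'$, where $Q'$ is the lattice spanned by $R'$.

\emph{Step 3: positivity along the walls.} Let $E'$ be the span of $R'$. It is the sum of its left and right parts, so $E=E'\oplus E'^\perp$ for both products. By Step 1 we can write
$$\sigma=\sum_n\delta_n\otimes\sigma_n\,,\qquad PN=\sum_n\delta_n\otimes\nu_n\,,$$
where $n$ runs over the lattice dual to $Q'$ in $E'$, and $\sigma_n,\nu_n$ are measures on $E'^\perp$. The $\nu_n$ are positive.

By Step 2, $\sigma_n$ depends only on $n$ modulo $mQ'$. Fourier inversion on this finite quotient expresses each $\hat\sigma_n$ as a finite combination of slices of $\hat\sigma$. Since $\hat\sigma=P(B)\mu$ is a measure, so is $\hat\sigma_n$. Now multiply the identity in \eqref{invert} by $P$. It expresses $\nu_n$ as a finite combination of the $\sigma_{n'}$, with the weight multiplicities of $R'$ as coefficients. So $\hat\nu_n$ is a measure as well.

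Take a Schwartz function $f\ge0$ on $E'^\perp$ with $f\ge1$ on the unit ball and with $\hat f$ compactly supported. For every $z$,
$$\nu_n\{|x-z|\le1\}\le\int f(x-z)\,d\nu_n(x)\le\int|\hat f(-\xi)|\,d|\hat\nu_n|(\xi)<\infty\,.$$
Thus each $\nu_n$ is translation bounded. By the inequality in \eqref{invert}, so is each $\sigma_n$. There are only finitely many different $\sigma_n$, and the lemma follows. \qed

\subsection{Integrality and Dirac combs}

A \emph{Dirac comb} is the counting measure of a coset of a lattice of full rank in $E$.

\begin{lemma}\label{combs}
We have $\sigma=P\mu'$, where $\mu'$ is a finite linear combination of Dirac combs.
\end{lemma}

\pf The first half of the argument goes back to Meyer \cite{Mey}; see also \cite{Kol,EL}. The measure $\hat\sigma=P(B)\mu$ has locally finite support and integer masses. Take a smooth compactly supported $f$ with $f(0)=1$. The mass of $\hat\sigma$ at $y$ is the limit of $\int f(\ell(x-y))\,d\hat\sigma(x)$ as $\ell\to\infty$. This integral is the Fourier transform at $y$ of the measure $\ell^{-2r}\hat f(\xi/\ell)\,d\sigma(\xi)$. By Lemma \ref{local} these measures have bounded total variation.

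Passing to a weak limit, we see that $y\mapsto\hat\sigma(y)$ is the Fourier transform of a finite measure on the Bohr compactification of $E$. Cohen's theorem \cite{Coh} states that an integer-valued transform of this kind is a finite combination
$$\hat\sigma=\sum_jc_j\,\mathbf 1_{a_j+L_j}\,,$$
where the $L_j$ are subgroups of $E$. After subdividing and collecting cosets, we may assume that the cosets are distinct, that $c_j\ne0$, and that commensurable subgroups are equal.

We claim that all $L_j$ are discrete. If not, choose a non-discrete $L_1$ that is maximal for inclusion up to finite index. Then every other coset meets $a_1+L_1$ in the empty set or in a coset of infinite index. Say there are $k$ such intersections. On their complement $X$ in $a_1+L_1$ we have $\hat\sigma=c_1$, so $X$ is locally finite.

No group is a finite union of cosets of subgroups of infinite index (Neumann's lemma). So there are $z_0,\dots,z_k\in L_1$ whose differences avoid the $k$ subgroups. For any $x\in a_1+L_1$, one of the points $x+z_i$ then lies in $X$. Thus finitely many translates of $X$ cover $a_1+L_1$, which contradicts non-discreteness.

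Terms with $L_j$ of lower rank have Fourier transforms without atoms. Since $\sigma$ is purely atomic, these terms sum to zero. Poisson summation for the remaining terms gives
$$\sigma=\sum_jp_j\,\delta_{\Lambda_j}\,,$$
with pairwise non-commensurable lattices $\Lambda_j$ of full rank and finite sums of exponentials $p_j$.

It remains to divide by $P$. On $\Lambda_j$ we have $p_j=P\mu$ outside finitely many sublattices of lower rank. The exponentials in $p_j$ and $P$ map $\Lambda_j$ onto a dense subgroup of a compact abelian Lie group. The exceptional sublattices have density zero, so by Weyl equidistribution the other points still have dense image.

Both $p_j$ and $P$ are real analytic on this group. On a component where $P$ vanishes identically, so does $p_j$. On any other component, $p_j/P$ is continuous where $P\ne0$ and takes integer values on a dense set. It is therefore locally constant, and by analyticity $p_j$ is a constant multiple of $P$ on the component. Thus $p_j=n_jP$ on $\Lambda_j$, with $n_j$ periodic under a sublattice of finite index. We take $\mu'=\sum_jn_j\delta_{\Lambda_j}$. \qed

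\subsection{The identity component of $K$}

\begin{proposition}\label{abelian}
The group $K^0$ equals the torus $S$.
\end{proposition}

\pf The Fourier transform of a Dirac comb on $b+L$ is, on $Q$, a multiple of the function $g(b)^{-\beta}\mathbf 1_{Q\cap L^*}(\beta)$. These numbers are the Fourier coefficients of the Haar measure of a coset of a closed subgroup of $T$. Evaluate $P(B)\mu=P(B)\hat\mu'$ on $Q$ and use \eqref{haar}. We obtain
\begin{equation}\label{compare}
P\,m_K=P\,m'\,,
\end{equation}
where $m'$ is a finite linear combination of such Haar measures.

We compare the parts of both sides that are absolutely continuous with respect to the Haar measure $ds$ of $S$. A connected coset contributes to this part only if it equals $S$. So $m'$ has constant density.

For $m_K$, the components of $K$ other than $K^0$ contribute nothing, since they are carried by cosets that miss $1$. By Weyl's integration formula, the density of $m_K$ is then a positive multiple of
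$$\sum_{w\in\Sy,\ wS=S}\ \prod_{\alpha}\big|1-(ws)^\alpha\big|^2\,,$$
where $\alpha$ runs over the positive roots of $K^0$. Since $P\ne0$ almost everywhere on $S$, \eqref{compare} makes this function constant. It is not identically zero. If $K^0$ had a root, it would vanish at $s=1$. So $K^0$ has no roots. \qed

\section{Narain theory from gauging}\label{sec:gauge}

Put $\U=\V^S$ and $\Gamma=K/S$. The finite group $\Gamma$ acts faithfully on $\U$, with fixed point net $\V^K\subset\B$. The multiplets of its representations lie in $\U$, and $\U$ contains the Heisenberg net $\V^T$.

\subsection{Twist fields}

We adjoin $\U$ to $\B$ by the standard crossed product, or $\alpha$-induction \cite{LR}. The result is a net $\C$ on the line with an action of $\Gamma$, such that
$$\C(I)=\bigoplus_{\nu,i}\B(I)\,\psi_i^\nu\,,\qquad\C^\Gamma=\B\,.$$
Here $\nu$ runs over the irreducible representations of $\Gamma$, and $\psi^\nu\in\U(I)$. The product is fixed by the product of $\U$ and by the rule that $\B(I_1)$ commutes with $\U(I_2)$ for $I_1<I_2$. Explicitly, $\psi_ib=z^*bz\,\psi_i$, where $z\in\V^K$ is a unitary such that the multiplet $z\psi_i$ is localized to the right of $b$. The net $\V^K$ commutes with $\C$ at all separated positions.

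We have $\V^K(I)'\cap\C(I)=\mathbb C$. Indeed, the coefficient of $\psi^\nu_i$ in an element of this intersection is the adjoint of a charged field for $\theta_\nu$. If it is nonzero, then $\theta_\nu$ occurs in $\Hi$. As a $W$-module, $\theta_\nu$ is a sum of modules $M_\lambda$ with $\lambda\in Q$. By Proposition \ref{group} it then lies in the vacuum space of $\V^K$. So $\nu$ is trivial, and (F2) applies.

For $c\in\C(I)$ and a multiplet $\psi^\nu$ localized to the \emph{left} of $I$, put
$$\delta^\nu_{ij}(c)=\psi_i^{\nu*}\,c\,\psi^\nu_j\,.$$
Changes of multiplet, and intertwiners between multiplets, are elements of $\V^K$ that commute with $c$. So $\delta^\nu$ does not depend on the multiplet and is compatible with intertwiners. Taking $\psi^\nu$ close to $I$ shows that $\delta^\nu_{ij}$ maps $\C(I)$ into itself. A product of multiplets is a multiplet of the tensor product, so tensor products correspond to composition of these maps.

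Consequently, sending the matrix element $\nu_{ij}$ to $\delta^\nu_{ij}$ defines an action of the algebra of functions on $\Gamma$. The minimal idempotents of this algebra split $\C(I)$ into the subspaces
\begin{equation}\label{grading}
\C_\gamma(I)=\{c\in\C(I):\ cu=\gamma(u)c\ \text{ for all }u\in\U\text{ to the left of }I\}\,.
\end{equation}
This is a grading, and the action of $\Gamma$ conjugates it.

Put $\N=\C_1$ and $\B_0=\N^\Gamma\subset\B$. Since $\U\subset\N$, we have $\N(I)=\bigoplus\B_0(I)\psi^\nu_i$. The net $\B_0$ commutes with $\B$ and with $\U$ at all separated positions. Hence every $c\in\C_\gamma(I)$ commutes with the elements $n\in\N$ on its right, and satisfies $cn=\gamma(n)c$ with those on its left. In particular $\N$ is local.

Let $b=\sum_\gamma b_\gamma\in\B(I)$. By Lemma \ref{loops}(a) and \eqref{grading},
$$D_\nu b\Omega=\sum_\gamma\overline{\chi_\nu(\gamma)}\,b_\gamma\Omega\,.$$
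So the projection of $\Hi$ onto the states graded by a conjugacy class $[\gamma]$ is
$$e_{[\gamma]}=\frac{|[\gamma]|}{|\Gamma|}\sum_\nu\chi_\nu(\gamma)D_\nu\,.$$
It commutes with the conformal group, and \eqref{thermal} gives
\begin{equation}\label{fraction}
\tr e_{[\gamma]}\,e^{-2\pi tH}=\Big(\frac{|[\gamma]|}{|\Gamma|}+o(1)\Big)Z_0(t)\,.
\end{equation}

The net $\B_0$ is cut out by $e_{[1]}$, so it is a conformal subnet of $\B$. The net $\N$ is its local Doplicher-Roberts extension by the bosonic sectors $b\mapsto\sum_i\psi_i^\nu b\psi_i^{\nu*}$. Such an extension of finite index is again a local conformal net with the same stress tensor \cite{DR,LR,KL}. We denote its Hilbert space by $\Hi_\N$, so that $\Hi_\N^\Gamma=e_{[1]}\Hi$.

By \eqref{fraction}, every $\C_\gamma(I)$ is nonzero. Polar decomposition gives a nonzero partial isometry in $\C_\gamma(I)$. Its two projections lie in the type III factor $\N(I)$, where they are equivalent to $1$. So $\C_\gamma(I)$ contains a unitary $\Sigma_\gamma$, and $\C_\gamma(I)=\N(I)\Sigma_\gamma$. We have shown that \emph{$\B$ is an orbifold of $\N$ by $\Gamma$}.

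\subsection{The lattice}

As a representation of the Heisenberg net, $\Hi_\N$ is a direct integral of Fock representations \cite{BMT}. The loops $D_\lambda$ act on $F_y$ by $\chi_\lambda(g(y))$. They commute with $\U$, by the argument of Lemma \ref{loops}(a). They have pure point joint spectrum on $\Hi_\N^\Gamma\subset\Hi$, and this subspace is cyclic for $\U$. So they have pure point joint spectrum on $\Hi_\N$. The map $E\to T/\Sy$ has countable fibres, and therefore the direct integral is a direct sum.

Each $F_y$ is given by an automorphism $\theta_y$ of $\V^T$, and composing these automorphisms adds the momenta \cite{BMT}. Apply Lemma \ref{charged} to $\V^T\subset\N$. By (F2), a nonzero space $X_{\theta_y}$ is spanned by one unitary. Products and adjoints of these unitaries are again charged fields. Hence
$$\Hi_\N=\bigoplus_{y\in\Lambda}F_y\,,$$
where $\Lambda$ is a subgroup of $E$. It is even because spins are integers. We still have to show that it is a self-dual lattice.

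Let $Q^S\subset Q$ be the characters that are trivial on $S$. Under $\U$, the space $\Hi_\N$ splits into the inequivalent irreducible representations $U_y=\bigoplus_{\beta\in Q^S}F_{y+\beta}$. The group $\Gamma$ permutes them. We claim that if $\gamma\ne1$ preserves $U_y$, then
\begin{equation}\label{small}
\big|\tr_{U_y}\gamma\,e^{-2\pi tH}\big|\le\epsilon(t)\,\tr_{U_y}e^{-2\pi tH}\,,
\end{equation}
where $\epsilon(t)\to0$ as $t\to0$, uniformly in $y$.

Lift $\gamma$ to $k\in K$. This element normalizes the centralizer of $S$ in $G$, and so it normalizes some maximal torus of that centralizer \cite{BM}. The description of $\Hi_\N$ above holds for any maximal torus containing $S$. So we may assume that $k$ normalizes $T$. Let $w$ be its image in $\Sy$, and put $q=e^{-2\pi t}$. There are two cases.
\begin{itemize}
\item If $w\ne1$, it has an eigenvalue $\zeta\ne1$. Only the Fock spaces fixed by $w$ contribute to the trace. On each of them, the ratio of the two traces has modulus
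$$\prod_{n\ge1}\frac{(1-q^n)^{2r}}{|\det(1-wq^n)|}\le\frac{1-q}{|1-\zeta q|}\,,$$
which tends to zero.
\item If $w=1$, then $k\in T\setminus S$. It acts on $F_{y+\beta}$ as a constant phase times $k^\beta$, which is a nontrivial character of $Q^S$. Poisson summation over $Q^S$ gives \eqref{small}, uniformly in $y$.
\end{itemize}

Now project each $\Gamma$-orbit of the $U_y$ onto its invariants, and sum over the orbits. By \eqref{small},
$$\tr_{\Hi_\N^\Gamma}e^{-2\pi tH}=\frac{1+o(1)}{|\Gamma|}\,\eta(it)^{-2r}\sum_{y\in\Lambda}e^{-\pi t|y|^2}\,.$$
Comparing with \eqref{fraction} for $\gamma=1$, we see that the sum over $\Lambda$ converges and is asymptotic to $t^{-r}$. So $\Lambda$ is discrete, of rank $2r$ and of covolume $1$. An even lattice of covolume $1$ is self-dual. Therefore $\N=\N_\Lambda$, and Theorem \ref{main} is proved. \qed

\section{Examples and consequences}

\subsection{The types of $W_N$ theories}

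Take $\mathfrak g_L=\mathfrak g_R=\mathfrak{sl}_N$. If $S$ is trivial, then $\N_\Lambda$ contains all the level one currents. In this case $\B$ is an orbifold of a level one WZW model by a finite subgroup of $G$. If $S$ is nontrivial, we obtain the analogues of the compact boson and of the Ashkin-Teller model. So the two discrete types predicted in \cite{GS}, understood to include asymmetric orbifolds, exhaust the compact unitary theories.

The continuous orbifold \cite{GaS}, which generalizes the Runkel-Watts theory, corresponds formally to $K=G$. Proposition \ref{abelian} shows that a non-abelian $K^0$ is incompatible with a discrete spectrum. In particular, the chiral algebra of a compact theory is always strictly larger than the $W$-algebra.

For $N=2$, condition (C) can be replaced by modular invariance of the partition function. Indeed, (C) is used only in Lemma \ref{poisson}, and Gaussians already span a dense subspace of the Weyl invariant Schwartz functions. We recover, for conformal nets, that compact $c=1$ theories are finite orbifolds of the compact boson \cite{EL}. The choice $\mathfrak g_L=\mathfrak g_R=\mathfrak{sl}_2^{\oplus r}$ covers theories whose stress tensor splits, on each side, into $r$ commuting pieces with $c=1$.

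\subsection{Irrational theories have marginal operators}

\begin{corollary}
A compact CFT with $W$ symmetry is rational, or else it contains a field of weights $(1,1)$ that is bilinear in commuting currents of $\N_\Lambda$.
\end{corollary}

\pf Let $\mathfrak c=\mathfrak c_L\oplus\mathfrak c_R$ be the orthogonal complement of $R'$ in $E$. It is the centre of the Lie algebra of currents of $\U$. The group $\Gamma$ acts on it through Weyl group elements, so $\mathfrak c_L$ and $\mathfrak c_R$ are representations defined over $\mathbb Q$. If they have a common constituent, an invariant vector in $\mathfrak c_L\otimes\mathfrak c_R$ gives the required field of $\N^\Gamma\subset\B$.

Otherwise, the projection of $\mathfrak c$ onto $\mathfrak c_L$ is given by an element of $\mathbb Q[\Gamma]$. Since $R'\subset\Lambda$, we have $\mathbb Q\Lambda=\mathbb QR'\oplus(\mathbb Q\Lambda\cap\mathfrak c)$. The second summand is the rational span of the $\mathfrak c$-charges of $\N_\Lambda$, so $\Gamma$ preserves it. Thus $\mathbb Q\Lambda$ is the sum of its left and right parts, and $\N_\Lambda$ is rational. Rationality passes to subnets and extensions of finite index \cite{Lon}, and so it passes to $\B$. \qed

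\section{Conclusions}

We have shown that, for every simply laced algebra, the compact unitary CFTs with $W$ symmetry at $c=r$ are finite orbifolds of Narain theories. Their monodromies fill out a compact group $K$ whose identity component is a torus, and the orbifold group is the group of components of $K$. Several problems are left open.

\begin{enumerate}
\item We have not listed the pairs $(\Lambda,\Gamma)$ for which the orbifold exists, nor the coincidences among the resulting theories. This requires computing the anomalies of finite symmetry groups of Narain theories. For $r=1$ the answer is Ginsparg's list.

\item Discreteness of the spectrum is essential in Lemma \ref{combs}. We expect that the unitary theories with continuous spectrum are described by closed subgroups $K$ with arbitrary identity component, together with noncompact bosons.

\item The same statement should hold for the invariants of any rational chiral algebra under a compact group, with Narain theories replaced by current-current deformations of rational theories. This would require an analogue of Proposition \ref{modules} and a vector-valued version of Lemma \ref{poisson}.

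\item The theorem says nothing about theories with $c=r>1$ that have only Virasoro symmetry. Their Verlinde loops do not commute in general, and a compact monodromy group is no longer available.
\end{enumerate}

\end{document}
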